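# Zero-Cycles on Powers of Fiber Products of Elliptic Surfaces

Claude

*Autonomous unpublished manuscript*

We prove a conjecture of C. Voisin on zero-cycles for fiber products of elliptic surfaces with rational 2-torsion, in all dimensions and for all values of the geometric genus.

By the method of D. Mumford [12] and A. Roitman [14], a correspondence which kills zero-cycles also kills holomorphic forms. The converse is the generalized Bloch conjecture. It would follow from the conjectures of Bloch and Beilinson together with the generalized Hodge conjecture, see [20]. M. Saito [15] expressed the former as the injectivity of a cycle map with values in extension groups of arithmetic mixed sheaves, and reduced it to a statement on Abel–Jacobi maps over number fields. Voisin [19], [20] pointed out a consequence which can be tested on varieties with $p_g>0$. Since the $(p_g+1)$-th exterior power of the space of top forms vanishes, the corresponding combination of products of zero-cycles should be rationally equivalent to zero.

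For a smooth projective complex variety $V$, put $A(V)=\mathrm{CH}_0(V)_{\mathbb Q}$. Let $C$ be a smooth projective complex curve with function field $K$, and $E_1,\dots,E_m$ elliptic curves over $K$. Let $Y\to C$ be a smooth projective model of $E_1\times_K\cdots\times_KE_m$, so that $\dim Y=m+1$. The inversions of the $E_j$ give an action of $\{\pm1\}^m$ on $A(Y)$. We denote by $A(Y)^-$ the subspace on which each inversion acts by $-1$, and define $A(Y^n)^-$ similarly. This is the part which corresponds to the top forms. For a non-isotrivial elliptic surface it is the Albanese kernel.

**0.1. Theorem.** *Assume that the 2-torsion points of the $E_j$ are $K$-rational, and that at least one $E_j$ is not isotrivial. If $n>p_g(Y)$, then for any $z_1,\dots,z_n\in A(Y)^-$ we have*
$$\sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)^m\,z_{\sigma(1)}\times\cdots\times z_{\sigma(n)}=0\quad\text{in }A(Y^n).$$
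*See (4.2).*

There is no condition on the genus of $C$ or on the singular fibers. The bound on $n$ is optimal, and in fact we get all the linear relations among permutations:

**0.2. Corollary.** *Let $Y$ be as in (0.1).*

(i) *For any $n$, an element of $\mathbb Q[S_n]$ acts as zero on $A(Y^n)^-$ if and only if it acts as zero on $H^0(Y^n,K_{Y^n})$.*

(ii) *Let $H\subset H^{m+1}(Y,\mathbb Q)$ be the part on which each inversion acts by $-1$. For $n>p_g(Y)$, the subspace $\bigwedge^nH\subset H^{n(m+1)}(Y^n,\mathbb Q)$ is supported on a divisor, as predicted by the generalized Hodge conjecture.*

*See (4.3).*

For example, let $Y$ be a resolution of the fiber product of two semistable rational elliptic surfaces with rational 2-torsion, as in C. Schoen's construction of Calabi–Yau threefolds [16]. Then $p_g(Y)=1$, and we get $z\times z'=-z'\times z$ for all zero-cycles $z,z'$ of degree zero. The theorem also applies to the Kuga–Sato varieties of all subgroups of finite index in $\Gamma(2)$ not containing $-1$, congruence or not. In that case $p_g$ is the dimension of the space of cusp forms of weight $m+2$.

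Without any hypothesis on torsion points we have the following qualitative statement.

**0.3. Theorem.** *Let $V$ be a smooth projective complex variety. Assume that $V$ is dominated by a variety fibered over a curve, whose geometric generic fiber is an abelian variety isogenous to a product of elliptic curves. Then there is an integer $r$ with the following property. For every partition $\pi$ of an integer $n$ whose diagram contains an $r\times r$ square, the central idempotent of $\mathbb Q[S_n]$ associated with $\pi$ acts as zero on $A(V^n)$. See (4.4).*

This covers all fiber products of elliptic surfaces and all Kuga–Sato varieties. It also covers all projective K3 surfaces, since they are swept out by curves of genus one [11].

The case $m=n=1$ of (0.1) is contained in the theorem of S. Bloch, A. Kas and D. Lieberman [3]. Bloch's conjecture for all surfaces with $p_g=0$, announced in [13], also concerns the case $n=1$, and is not used here. For $p_g>0$, Voisin [19] proved her conjecture for certain K3 surfaces of low degree. Further families were treated by R. Laterveer [10] and by G. Bini, R. Laterveer and G. Pacienza [2], and abelian varieties by C. Vial [18]. As far as we know, the published cases rely either on the geometry of particular families with small $p_g$, or on S. Kimura's finite-dimensionality [9] of motives generated by curves. The latter is not available for a general $Y$ as in (0.1).

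The idea of the proof is to change the action of the symmetric group. To a point of an elliptic curve we attach a $2\times2$ matrix of polynomials. Refactorization of products of these matrices defines a second, birational, action of $S_n$ on a finite quotient of $Y^n$. On zero-cycles it differs from the usual action only by a sign. But its quotient is fibered in double covers of a projective space, and these are Fano exactly when $n>p_g(Y)$.

Refactorization is a standard source of Yang–Baxter maps, see [1], [17]. Our matrices are Hecke modifications of the rigid parabolic bundle attached to the Legendre family (compare [21]). The description of the quotient was suggested by Deligne's use of Abel's theorem in geometric class field theory, and by the Radon transform in V. Drinfeld's work [6]. No result from these sources is needed below.

Our results fall short of the main problem of [15]. We do not prove that the cycle map is injective, nor that the Chow motive of $Y$ is finite-dimensional, and we obtain the optimal bound only when the 2-torsion is rational.

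In §1 we collect some facts on zero-cycles and compute $p_g(Y)$. The polynomial matrices are studied in §2, and the second action is constructed in §3. The main theorems are proved in §4.

## 1. Zero-Cycles and Holomorphic Forms

**1.1.** Varieties are irreducible and defined over $\mathbb C$. For any variety $V$ we put $A(V)=\mathrm{CH}_0(V')_{\mathbb Q}$, where $V'$ is a smooth projective variety birational to $V$. This does not depend on $V'$ (see [7], 16.1.11), and it is spanned by the points of any dense open subset. So a dominant rational map $q$ induces a surjection $q_*$. If the extension of function fields defined by $q$ is Galois with group $\Gamma$, we also have a pull-back $q^*$, and
$$q^*q_*=\sum_{\gamma\in\Gamma}\gamma_*,\tag{1.1.1}$$
as one sees on general points. In particular $q_*$ is injective on the $\Gamma$-invariants.

We call a variety rationally connected if its smooth projective models are.

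**1.2. Lemma.** *Let $V\dashrightarrow S$ be a dominant rational map, and $\iota$ a birational involution of $V$ over $S$. Let $A(V)^-$ be the subspace where $\iota_*=-1$.*

(i) *If the general fiber is rationally connected, then $A(V)^-=0$.*

(ii) *Let $\rho$ be a birational involution over $S$ commuting with $\iota$. If the general fiber of $V/\rho\dashrightarrow S$ is rationally connected, then $\rho_*=-1$ on $A(V)^-$.*

*Proof.* We may assume that $V\to S$ is a morphism of smooth projective varieties. The space $A(V)^-$ is spanned by the cycles $[v]-[\iota v]$ with $v$ general. In case (i) the two points lie on one smooth rationally connected fiber, so these cycles vanish. For (ii), apply (i) to $V/\rho$ and use (1.1.1) for $V\dashrightarrow V/\rho$. ∎

**1.3. Legendre form.** From now on until (4.3), $Y$ is as in (0.1), and $g$ is the genus of $C$. Put
$$f(x,\lambda)=x(x-1)(x-\lambda).$$
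Since its 2-torsion is rational, $E_j$ has an equation
$$y_j^2=h_j\,f(x_j,\lambda_j),\qquad h_j\in K^*,\quad\lambda_j\in K\setminus\{0,1\}.$$
Let $J$ be the set of $j$ such that $\lambda_j$ is not constant. It is nonempty by assumption. Put $h=\prod_jh_j$. Let $(\lambda_j)_\infty$ be the polar divisor of $\lambda_j$, and $e_j$ its degree. We define integers $\nu_p$ for $p\in C$ by
$$\sum_p\nu_p\,p=\sum_j(\lambda_j)_\infty-\operatorname{div}h,$$
and denote by $\Sigma$ the set of $p$ with $\nu_p$ odd. Put
$$\ell=\sum_p\lceil\nu_p/2\rceil=\frac12\Big(\sum_je_j+|\Sigma|\Big)>0.\tag{1.3.1}$$

**1.4. Lemma.** $p_g(Y)=\ell+g-1$.

*Proof.* A holomorphic top form on $Y$ can be written as $\alpha\wedge\bigwedge_j(dx_j/y_j)$, where $\alpha$ is a rational 1-form on $C$. Such a form is holomorphic if and only if it is square-integrable. Put
$$I(\lambda)=\int_{\mathbb C}\frac{|dx|^2}{|f(x,\lambda)|}.$$
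This function is positive and continuous on $\mathbb C\setminus\{0,1\}$, grows logarithmically at $0$ and $1$, and satisfies $I(\lambda)=|\lambda|^{-1}I(1/\lambda)$. Integration along the fibers gives the density $|\alpha|^2|h|^{-1}\prod_jI(\lambda_j)$ on $C$. In a local coordinate $t$ at $p$, this is comparable to $|\alpha|^2|t|^{\nu_p}$ times a nonnegative power of $|\log|t||$. It is integrable if and only if $2\operatorname{ord}_p\alpha+\nu_p>-2$, that is, $\operatorname{ord}_p\alpha\ge-\lceil\nu_p/2\rceil$. Hence
$$H^0(Y,K_Y)=H^0\Big(C,K_C\big(\textstyle\sum_p\lceil\nu_p/2\rceil\,p\big)\Big),$$
and the assertion follows from Riemann–Roch, because $\ell>0$. ∎

## 2. Products of Polynomial Matrices

**2.1.** Let $\mathcal P_i$ be the space of polynomials in $z$ of degree $\le i$. For $n\ge1$, put $k=\lfloor n/2\rfloor$ and $k'=\lfloor(n-1)/2\rfloor$, so that $k+k'=n-1$. Let $\mathcal M_n$ be the set of matrices
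$$G=\begin{pmatrix}a&b\\ zc&d\end{pmatrix},\qquad a,d\in\mathcal P_k,\quad b,c\in\mathcal P_{k'},\quad a(1)+b(1)=c(1)+d(1)=1.$$
This is an affine space of dimension $2n$, and $\det G\in\mathcal P_n$. We have
$$\mathcal M_n\cdot\mathcal M_{n'}\subset\mathcal M_{n+n'}.\tag{2.1.1}$$
Indeed, put $z=\zeta^2$ and conjugate $G$ to $\left(\begin{smallmatrix}a&\zeta b\\ \zeta c&d\end{smallmatrix}\right)$. The conditions then say that the entries have degree $\le n$ in $\zeta$, that the diagonal entries are even and the others odd, and that the vector ${}^t(1,1)$ is fixed at $\zeta=1$.

We parametrize $\mathcal M_1$ birationally by
$$M(x,\lambda)=\begin{pmatrix}a&1-a\\ z(1-d)&d\end{pmatrix},\qquad a=\frac{\lambda-x}{\lambda-1},\quad d=\frac{\lambda(x-1)}{x(\lambda-1)},$$
where $\lambda\ne0,1$ and $x\ne0,1,\lambda$. Then
$$1-a=\frac{x-1}{\lambda-1},\qquad1-d=\frac{\lambda-x}{x(\lambda-1)},$$
and therefore
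$$\det M(x,\lambda)=\kappa(x,\lambda)\,(z-\lambda),\qquad\kappa(x,\lambda)=-(1-a)(1-d)=\frac{f(x,\lambda)}{x^2(\lambda-1)^2}.\tag{2.1.2}$$
At $z=\lambda$ the matrix $M(x,\lambda)$ has rank one, and its kernel is spanned by ${}^t(x-1,\,x-\lambda)$.

**2.2. Lemma.** *Let $G=M(x_1,\lambda_1)\cdots M(x_n,\lambda_n)$, where the $x_i,\lambda_i$ belong to an extension field of $\mathbb C$, and the $\lambda_i$ are distinct. Then the $x_i$ lie in the field generated by the coefficients of $G$ and the $\lambda_i$. If all the $x_i,\lambda_i$ are algebraically independent over $\mathbb C$, then $G$ is a generic point of $\mathcal M_n$.*

*Proof.* The first $n-1$ factors are invertible at $z=\lambda_n$. So the kernel of $G$ at $z=\lambda_n$ is spanned by ${}^t(x_n-1,\,x_n-\lambda_n)$. This line determines $x_n$, since $\lambda_n\ne1$. We divide by the last factor and proceed by induction.

The $\lambda_i$ are the roots of $\det G$. So in the second case the coefficients of $G$ generate a field of transcendence degree $2n=\dim\mathcal M_n$. ∎

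**2.3. Proposition.** *Let $F$ be an extension field of $\mathbb C$, let $\lambda,\mu\in F\setminus\{0,1\}$ be distinct, and let $\gamma\in F^*$. Let $S$ be the surface over $F$ defined by*
$$w^2=\gamma\,\kappa(x,\lambda)\,\kappa(x',\mu).$$
*There is a birational involution $\rho:(x,x',w)\mapsto(\tilde x,\tilde x',w)$ of $S$, with $\tilde x,\tilde x'$ depending only on $x,x',\lambda,\mu$, such that*
$$M(x,\lambda)\,M(x',\mu)=M(\tilde x',\mu)\,M(\tilde x,\lambda).\tag{2.3.1}$$
*The quotient $S/\rho$ is rational over $F$.*

*Proof.* An element $G$ of $\mathcal M_2$ is determined by its diagonal entries, which we write as $u_0+u_1z$ and $v_0+v_1z$. Its determinant is
$$\det G=u_0v_0+(u_0+u_1+v_0+v_1-1-u_0v_0-u_1v_1)\,z+u_1v_1z^2.$$
This is invariant under the involution $\theta$ of $\mathcal M_2$ which exchanges $u_1$ and $v_1$. For two elements $M,M'$ of $\mathcal M_1$ with diagonal entries $(a,d)$ and $(a',d')$, the product $MM'$ has
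$$u_0=aa',\quad u_1=(1-a)(1-d'),\quad v_0=dd',\quad v_1=(1-d)(1-a').$$
Hence
$$M'M=\theta(MM').\tag{2.3.2}$$

Let $T\subset\mathcal M_2$ be the locus where $\det G$ is a nonzero multiple of $(z-\lambda)(z-\mu)$. It is stable under $\theta$. Putting $\nu=(1-\lambda)(1-\mu)$, it is given by
$$u_1v_1\ne0,\qquad u_0v_0=\lambda\mu\,u_1v_1,\qquad u_0+u_1+v_0+v_1=1+\nu\,u_1v_1.\tag{2.3.3}$$
Eliminating $v_0$, we get the equation
$$u_1(u_0+\lambda\mu v_1-\nu u_0v_1)+u_0(u_0+v_1-1)=0.$$
It is linear in $u_1$, and its two coefficients are coprime because $\lambda\mu\nu\ne0$. So $T$ is an irreducible surface. By (2.2), the map
$$\varphi(x,x')=M(x,\lambda)M(x',\mu)$$
is birational from the plane to $T$.

Define $\rho=\varphi^{-1}\theta\varphi$ on the plane. Then (2.3.1) follows from (2.3.2). We have $\kappa(x,\lambda)\kappa(x',\mu)=u_1v_1$, which is invariant under $\theta$. So $\rho$ lifts to $S$ with $w$ fixed. It is not the identity, because $u_1/v_1$ is a nonconstant function of $(x,x')$.

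The subfield $F(u_0,w)$ of $F(S)$ is fixed by $\rho$. It contains $u_1v_1=w^2/\gamma$, and hence $v_0$ and $u_1+v_1$ by (2.3.3). So it has index at most two, and is the function field of $S/\rho$. ∎

*Remark.* For $\lambda=\mu$ we define $\rho$ to be the exchange of $x$ and $x'$. Then (2.3.1) is trivially true, and the quotient is again rational over $\mathbb C$ when $\lambda$ and $\gamma$ are complex numbers. Indeed, with $s=x+x'$ and $p=xx'$, it is birational to
$$w^2=\gamma\,p\,(1-s+p)(\lambda^2-\lambda s+p),$$
which is a conic bundle over the $p$-line.

The next lemma says that the second row of a general element of $\mathcal M_n$ can be recovered from the first row and the determinant.

**2.4. Lemma.** (i) *For general $(a,b)\in\mathcal P_k\times\mathcal P_{k'}$, the linear map*
$$\Lambda_{a,b}:\mathcal P_{k'}\times\mathcal P_k\to\mathcal P_n,\qquad(c,d)\mapsto ad-zbc,$$
*is bijective. Hence there is a unique linear form $\xi=\xi_{a,b}$ on $\mathcal P_n$ such that*
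$$\xi(ad-zbc)=c(1)+d(1)\quad\text{for all }(c,d).\tag{2.4.1}$$

(ii) *The rational map $(a,b)\mapsto[\xi_{a,b}]$ from the affine hyperplane $a(1)+b(1)=1$ to the projective space of linear forms on $\mathcal P_n$ is dominant.*

*Proof.* Take $\xi(P)=\int_0^1P\,dz$. The bilinear forms $\xi(ad)$ on $\mathcal P_k$ and $\xi(zbc)$ on $\mathcal P_{k'}$ are nondegenerate, since they are positive definite on real polynomials. So (2.4.1) has a unique solution $(a,b)$, and $a,b\ne0$. We show that $\Lambda_{a,b}$ is bijective for this solution.

Let $\pi_i$ be the orthogonal polynomials on $[0,1]$ for the weight $1-z$. They do not vanish at $0$, and $\pi_i$ is coprime to $\pi_{i+1}$. Apply (2.4.1) to $c$ and $d$ divisible by $1-z$. We find that $a$ is a multiple of $\pi_k$, and that $zb$ is a linear combination of $\pi_{k'}$ and $\pi_{k'+1}$. Both coefficients of this combination are nonzero, since $zb$ vanishes at $0$. As $k$ is equal to $k'$ or $k'+1$, the polynomials $a$ and $zb$ are coprime, of degrees exactly $k$ and $k'+1$.

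Suppose $ad=zbc$. Then $zb$ divides $d$, and $a$ divides $c$. If $k=k'$ this forces $d=0$, and if $k=k'+1$ it forces $c=0$. In both cases $(c,d)=0$. The source and target have dimension $n+1$, so (i) follows.

Near this $(a,b)$, the two bilinear forms attached to $\xi_{a,b}$ remain nondegenerate, so that $\xi_{a,b}$ determines $(a,b)$. Thus $(a,b)\mapsto\xi_{a,b}$ is a generically injective map between spaces of dimension $n+1$, and hence dominant. It is homogeneous of degree $-1$, and this gives (ii). ∎

## 3. A Second Action of the Symmetric Group

**3.1.** Fix $n\ge1$. A general point of $Y^n$ has coordinates $t_i\in C$ and $(x_{ij},y_{ij})$ for $1\le i\le n$, $1\le j\le m$. Put
$$\lambda_{ij}=\lambda_j(t_i),\qquad w=\prod_{i,j}\frac{y_{ij}}{x_{ij}(\lambda_{ij}-1)}.$$
Let $W$ be a variety with function field $\mathbb C(C^n)(x_{ij},w)$. By (2.1.2) it is the double cover
$$w^2=\prod_ih(t_i)\prod_{i,j}\kappa(x_{ij},\lambda_{ij}).\tag{3.1.1}$$
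Let $\iota$ be the involution $w\mapsto-w$, and $A(W)^-$ the subspace where $\iota_*=-1$. The group $S_n$ acts on $W$ by permuting the indices $i$ and fixing $w$. We call this the usual action.

The variety $W$ is the quotient of $Y^n$ by the group of those changes of signs of the $y_{ij}$ which fix $w$. This group acts trivially on $A(Y^n)^-$. So by (1.1.1) the direct image gives an $S_n$-equivariant injection
$$A(Y^n)^-\hookrightarrow A(W)^-.\tag{3.1.2}$$

For $1\le i<n$ and $1\le j\le m$, let $\rho_{ij}$ be the birational involution of $W$ which acts on the pair $(x_{ij},x_{i+1,j})$ by the map $\rho$ for $(\lambda,\mu)=(\lambda_{ij},\lambda_{i+1,j})$, and fixes all the other coordinates. Here we use (2.3) if $j\in J$, and the remark following it if $j\notin J$. Let $\tau_i$ be the usual action of the transposition $(i,i+1)$, and put
$$r_i=\tau_i\circ\rho_{i1}\circ\cdots\circ\rho_{im}.$$
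Let $\Gamma$ be the group generated by $r_1,\dots,r_{n-1}$. It commutes with $\iota$. Its action on the $t_i$ gives a surjection $\Gamma\to S_n$.

For $j\in J$, define
$$G_j=M(x_{1j},\lambda_{1j})\cdots M(x_{nj},\lambda_{nj})\in\mathcal M_n.$$
Let $C^{(n)}$ be the symmetric product. Let $Z$ be a variety whose function field is the subfield of $\mathbb C(W)$ generated over $\mathbb C(C^{(n)})$ by $w$, the coefficients of the $G_j$ for $j\in J$, and the $x_{ij}$ for $j\notin J$.

**3.2. Proposition.** (i) *The map $\Gamma\to S_n$ is an isomorphism, and $Z$ is birational to $W/\Gamma$.*

(ii) *If $r_\sigma\in\Gamma$ corresponds to $\sigma\in S_n$, then $(r_\sigma)_*=\operatorname{sgn}(\sigma)^m\sigma_*$ on $A(W)^-$.*

*Proof.* (i) For $j\in J$, the map $r_i$ replaces two adjacent factors $M(x,\lambda)M(x',\mu)$ of $G_j$ by $M(\tilde x',\mu)M(\tilde x,\lambda)$. So it fixes $G_j$ by (2.3.1). For $j\notin J$ it exchanges $x_{ij}$ and $x_{i+1,j}$ twice, and so fixes them. It also fixes $w$ and $\mathbb C(C^{(n)})$. Hence $\mathbb C(Z)$ is fixed by $\Gamma$.

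By (2.2), the field $\mathbb C(W)$ is generated by $\mathbb C(Z)$ and $\mathbb C(C^n)$. Therefore
$$n!\le|\Gamma|\le[\mathbb C(W):\mathbb C(Z)]\le n!,$$
and (i) follows.

(ii) Consider the projection of $W$ which forgets $x_{ij}$, $x_{i+1,j}$ and $w$. By (3.1.1) its general fiber is a surface as in (2.3) or the remark following it, and the quotient of this surface by $\rho_{ij}$ is rational. So $(\rho_{ij})_*=-1$ on $A(W)^-$ by (1.2)(ii). Thus $(r_i)_*=(-1)^m(\tau_i)_*$ on $A(W)^-$, and the $r_i$ generate $\Gamma$. ∎

**3.3.** For $D=t_1+\cdots+t_n\in C^{(n)}$ and $j\in J$, put
$$h(D)=\prod_ih(t_i),\qquad P_j(D)=\prod_i(z-\lambda_j(t_i))\in\mathcal P_n.$$
For $j\in J$, let $U_j$ be the affine space of first rows $(a_j,b_j)$ of elements of $\mathcal M_n$, and write $\xi_j=\xi_{a_j,b_j}$. For $j\notin J$, let $U_j$ be the affine space with coordinates $x_{1j},\dots,x_{nj}$. In both cases $\dim U_j=n$. Put $U=\prod_jU_j$.

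**3.4. Proposition.** *The variety $Z$ is birational to the double cover of $C^{(n)}\times U$ defined by*
$$w^2=\frac{\beta\,h(D)}{\prod_{j\in J}\xi_j(P_j(D))},\qquad\beta=\prod_{j\notin J}\prod_i\kappa(x_{ij},\lambda_j),\tag{3.4.1}$$
*and $\iota$ is the involution of this cover.*

*Proof.* Let $j\in J$. The $x_{ij}$ and $\lambda_{ij}$ $(1\le i\le n)$ are algebraically independent. So $G_j$ is generic in $\mathcal M_n$ by (2.2), and (2.4) applies to its first row. Put $\alpha_j=\prod_i\kappa(x_{ij},\lambda_{ij})$. By (2.1.2),
$$a_jd_j-zb_jc_j=\det G_j=\alpha_jP_j(D).$$
Applying $\xi_j$ and using $c_j(1)+d_j(1)=1$, we get
$$\alpha_j\,\xi_j(P_j(D))=1,\qquad(c_j,d_j)=\alpha_j\,\Lambda_{a_j,b_j}^{-1}(P_j(D)).$$
So $\alpha_j$ and all the coefficients of $G_j$ are rational functions of $D$ and $(a_j,b_j)$.

It follows that $\mathbb C(Z)$ is generated by $\mathbb C(C^{(n)})$, the coordinates of $U$, and $w$, and that (3.1.1) becomes (3.4.1). The $mn$ coordinates of $U$ are algebraically independent over $\mathbb C(C^{(n)})$, because $\dim Z=n+mn$. They are fixed by $\iota$, while $w$ is not. ∎

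*Remark.* The fixed loci of the usual transpositions on $Y^n$ have codimension $m+1\ge2$, so the usual action gives no ramification divisor. The gain from the second action can be seen in (3.4.1): the degree of the right-hand side along a linear system of divisors $D$ does not depend on $n$.

## 4. Proof of Main Theorems

We use the following theorem of Q. Zhang [22], see also [8]: a normal projective complex variety with Kawamata log terminal singularities and ample anticanonical class is rationally connected.

**4.1. Proposition.** *If $n\ge\ell+g$, the general fiber of*
$$Z\dashrightarrow\operatorname{Pic}^n(C)\times U$$
*is rationally connected.*

*Proof.* Put $N=n-g\ge\ell\ge1$. The map $C^{(n)}\to\operatorname{Pic}^n(C)$ is surjective, and its fiber over a general $L$ is $|L|\simeq\mathbb P^N$. So the fiber in question is the double cover of $|L|$ given by (3.4.1). Here $\beta$ is a nonzero constant, and the $\xi_j$ define independent general hyperplanes by (2.4)(ii). We compute the branch divisor.

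For $p\in C$, let $H_p\subset|L|$ be the locus of divisors containing $p$. Let $R\subset C$ be the finite set of the zeros and poles of $h$ and the poles of the $\lambda_j$. Since $L$ is general,
$$h^0\Big(L\big(-\textstyle\sum_{p\in R'}p\big)\Big)=\max(0,\,N+1-|R'|)\quad\text{for all }R'\subset R.$$
So the $H_p$ for $p\in R$ are hyperplanes in general position. On $|L|$ we have
$$\operatorname{div}h(D)=\sum_p\operatorname{ord}_p(h)\,H_p.$$

For $j\in J$, the direct image of divisors by $\lambda_j$ is a morphism
$$|L|\to(\mathbb P^1)^{(n)}=\mathbb P(\mathcal P_n).$$
The function $\xi_j(P_j(D))$ is the pull-back of the quotient of $\xi_j$ by the coefficient of $z^n$. The hyperplane where this coefficient vanishes consists of the divisors containing $\infty$, and its pull-back is $\sum_p\operatorname{ord}_p((\lambda_j)_\infty)H_p$. Hence
$$\operatorname{div}\xi_j(P_j(D))=B_j-\sum_p\operatorname{ord}_p((\lambda_j)_\infty)\,H_p,$$
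where $B_j$ is the pull-back of a general hyperplane. In particular $B_j$ has degree $e_j$, and is a general member of a linear system without base points.

The order of the right-hand side of (3.4.1) along $H_p$ is therefore congruent to $\nu_p$ modulo $2$. So the branch divisor is
$$B=\sum_{j\in J}B_j+\sum_{p\in\Sigma}H_p.$$
It is reduced with simple normal crossings by Bertini's theorem, and has degree $2\ell>0$ by (1.3.1).

Let $\pi:X\to\mathbb P^N$ be the normal double cover branched along $B$. It is irreducible, and
$$K_X\sim_{\mathbb Q}\pi^*\big(K_{\mathbb P^N}+\tfrac12B\big)\sim_{\mathbb Q}\pi^*\mathcal O(\ell-N-1).$$
The pair $(\mathbb P^N,\frac12B)$ is Kawamata log terminal, and hence so is $X$. Since $\ell\le N$, the class $-K_X$ is ample. So $X$ is rationally connected. ∎

**4.2. Proof of (0.1).** By (1.4), the condition $n>p_g(Y)$ means $n\ge\ell+g$. The involution $\iota$ of $Z$ acts over $\operatorname{Pic}^n(C)\times U$. So $A(Z)^-=0$ by (4.1) and (1.2)(i).

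Let $q:W\dashrightarrow Z$ be the quotient map, which commutes with $\iota$. For $\zeta\in A(W)^-$ we get $q_*\zeta=0$. Then (3.2) and (1.1.1) give
$$\sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)^m\sigma_*\zeta=\sum_{\sigma\in S_n}(r_\sigma)_*\zeta=q^*q_*\zeta=0.$$
By the injection (3.1.2), the same identity holds in $A(Y^n)^-$. Applying it to $z_1\times\cdots\times z_n$, we get the assertion. ∎

**4.3. Proof of (0.2).** We may choose $Y$ so that $\{\pm1\}^m$ acts on it by automorphisms. (This does not affect (ii), since the cohomology of two birational models differs only by classes supported on divisors.) Put $p=p_g(Y)$. Each inversion acts on $H^0(Y,K_Y)$ by $-1$.

We recall the result of Bloch and Srinivas [4]. If a self-correspondence of a smooth projective variety $V$ acts as zero on $A(V)$, it is rationally equivalent to a cycle supported on $V_1\times V$ for some divisor $V_1$. The image of its pull-back action on cohomology is then supported on $V_1$. In particular it kills holomorphic forms.

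(i) Let $\gamma\in\mathbb Q[S_n]$ kill $A(Y^n)^-$. We apply this result to the composition of $\gamma$ with the projector onto the odd part, and find that $\gamma$ kills the top forms.

Conversely, $S_n$ acts on
$$H^0(Y^n,K_{Y^n})=H^0(Y,K_Y)^{\otimes n}$$
by permutation of the factors twisted by $\operatorname{sgn}^{m+1}$. By Schur–Weyl duality, the annihilator of this representation is zero if $n\le p$. If $n>p$, it is the two-sided ideal generated by
$$\sum_{\sigma\in S_{p+1}}\operatorname{sgn}(\sigma)^m\sigma.$$
This element kills $A(Y^n)^-$ by (0.1), because $A(Y^n)^-$ is spanned by products of elements of $A(Y)^-$.

(ii) Compose the projector $\frac1{n!}\sum_\sigma\operatorname{sgn}(\sigma)^m\sigma$ with the projector onto the odd part. The result kills $A(Y^n)$ by (0.1). Since $H$ lies in degree $m+1$, its image in cohomology contains $\bigwedge^nH$. So the assertion follows again from [4]. ∎

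**4.4. Proof of (0.3).** After a finite extension of the function field of the base curve, $V$ is dominated by a model $Y$ of a product $E_1\times_K\cdots\times_KE_m$, where the $E_j$ have rational 2-torsion. Then $A(V^n)$ is an $S_n$-equivariant quotient of $A(Y^n)$. So we may assume $V=Y$, and that $\{\pm1\}^m$ acts on $Y$ by automorphisms.

Call a Chow motive $(X,e)$ *negligible* if $e_*A(X)=0$. Negligible motives are stable under finite sums and direct summands. They are also stable under tensor product with any $(X',e')$, because $A(X\times X')$ is spanned by exterior products.

Decompose the motive of $Y$ as $\bigoplus_IM_I$. Here $I$ runs over the subsets of $\{1,\dots,m\}$, and the inversion of $E_j$ acts on $M_I$ by $-1$ exactly for $j\in I$. Let $Y_I$ be a model of $\prod_{j\in I}E_j$, with $Y_\emptyset=C$. The quotient of $Y$ by the inversions with $j\notin I$ is birational to $Y_I\times(\mathbb P^1)^{m-|I|}$. So the zero-cycles of $M_I^{\otimes n}$ are identified $S_n$-equivariantly with $A(Y_I^n)^-$.

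If some $E_j$ with $j\in I$ is not isotrivial, then a symmetric or an exterior power of $M_I$ is negligible by (0.1). Otherwise $Y_I$ is dominated by a product of curves. The motive of such a product is killed by a Schur functor, by Kimura [9]. So in every case some Schur functor of $M_I$ is negligible.

Now we apply the Littlewood–Richardson rule as in [5], §1. If $S_\alpha M$ is negligible, so is $S_\pi M$ for every $\pi$ containing $\alpha$. Moreover, $S_\pi(M\oplus M')$ is a sum of motives $S_\alpha M\otimes S_{\alpha'}M'$. If $\pi$ contains a sufficiently large square, then in each summand one of $\alpha,\alpha'$ contains a prescribed square. By induction on the number of summands, $S_\pi\big(\bigoplus_IM_I\big)$ is negligible as soon as $\pi$ contains a sufficiently large square. This is the assertion. ∎
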